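\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bits}{\{\pm1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\corr}{\mathrm{corr}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\calJ}{\mathcal{J}}

\title{Adaptive Tolerant Junta Testing via Set Disjointness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the adaptive query complexity of tolerant junta testing is governed by how well the set disjointness matrix can be approximated under product distributions. One explicit tester has query complexity polynomial in the cost of the best $L_2$ approximation. Conversely, every tester yields an $L_1$ approximation, and a distribution-free statistical query algorithm for agnostically learning conjunctions, of polynomially related cost. It follows that a $2^{k^{o(1)}}$-query tester with gap $1/k$ would give super-logarithmic lower bounds for $\Sigma_2$ communication, and that under the randomized Exponential Time Hypothesis no tester with inverse-polynomial gap runs in time $2^{o(k)}$. We also prove that quantum testers with gap $\eps$ need $(k/\log(1/\eps))^{\Omega(\log(1/\eps))}$ queries.
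\end{abstract}

\section{Introduction}

A function $f:\bits^n\to\bits$ is a \emph{$k$-junta} if some $k$ of its variables determine its value. We write $\calJ_k$ for the class of $k$-juntas, and $\dist(f,\calJ_k)$ for the least fraction of values of $f$ that must be changed to obtain one.

\paragraph{Tolerant Junta Testing.}
A tolerant tester~\cite{PRR06} must tell $\dist(f,\calJ_k)\le\eps_1$ from $\dist(f,\calJ_k)\ge\eps_2$. This amounts to estimating the distance to within the gap $\eps_2-\eps_1$. Let $Q(k,\eps)$ be the number of adaptive queries needed, for every $n$, to estimate $\dist(f,\calJ_k)$ to within $\pm\eps$ with probability $2/3$. The following is known.
\begin{itemize}
\item Without adaptivity, Nadimpalli and Patel~\cite{NP24} determined the complexity to be $2^{\widetilde\Theta(\sqrt{k\log(1/\eps)})}$, up to a $\poly(k/\eps)$ factor. They asked what happens with adaptivity, and whether the running time can be made polynomial in the number of queries.
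\item With adaptivity, Chen, Patel and Servedio~\cite{CPS26} improved on~\cite{DMN19,ITW21} with a $2^{k^{1/3}\mathrm{polylog}(k/\eps)}$-query tester. The best lower bound, due to Chen and Patel~\cite{CP23}, is $k^{\Omega(\log(1/\eps))}$.
\item The tester of~\cite{CPS26} was modeled on an agnostic learner for conjunctions (see also~\cite{DKR25}). That work describes the resemblance as mysterious, and gives no reduction in either direction.
\item Tal and Yuan~\cite{TY26} found a parameter regime in which $\poly(k)$ quantum queries suffice, while classical testers need $k^{\Omega(\log k)}$.
\end{itemize}

\paragraph{Approximating Disjointness.}
For $T,S\subseteq[n]$ let $g_S(T):=\one\{T\subseteq S\}$. This is the disjointness matrix with its second argument complemented.

\begin{definition}
The \emph{weight} of a matrix $A$ is the least $\sum_j|c_j|$ over all representations $A(T,S)=\sum_jc_ju_j(T)v_j(S)$ with $|u_j|,|v_j|\le1$. For $p\in\{1,2\}$, let $W_p(n,\delta)$ be the least $W$ with the following property. For all distributions $P,\nu$ on subsets of $[n]$, some $A$ of weight at most $W$ satisfies
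\[
\E_{T\sim P,\ S\sim\nu}\big[\,|g_S(T)-A(T,S)|^p\,\big]\le\delta^p .
\]
\end{definition}

Here $T$ and $S$ are independent. Our main result bounds the adaptive complexity on both sides by these quantities, which involve neither queries nor Boolean functions.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that for all $k\ge C$ and $2^{-k/C}\le\eps\le1/2$,
\begin{align*}
\text{(i)}\qquad Q(k,\eps)&\le (k/\eps)^C\cdot W_2\big(\lceil Ck\log(k/\eps)\rceil,(\eps/k)^C\big)^C,\\
\text{(ii)}\quad\ W_1(k,\eps)&\le (k/\eps)^C\cdot Q\big(4k,(\eps/k)^C\big)^C .
\end{align*}
\end{theorem}

Both directions keep $k$ nearly linear. So for inverse-polynomial gaps, a bound of the form $2^{k^{\alpha+o(1)}}$ passes from $W_2$ to $Q$, and from $Q$ to $W_1$, with the same $\alpha$.

The same proofs turn the resemblance found in~\cite{CPS26} into reductions. Statistical queries (SQs) and correlational estimators are defined in Section~\ref{sec:sq}.

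\begin{theorem}\label{thm:learning}
There is a constant $C$ such that the following hold for $k\ge C$ and $2^{-k/C}\le\eps\le1/2$.
\begin{enumerate}
\item[(a)] Monotone conjunctions on $k$ variables can be properly and agnostically learned to excess error $\eps$, under any unknown distribution, with SQ complexity $\poly\big(k/\eps,\,Q(4k,(\eps/k)^C)\big)$.
\item[(b)] Suppose that for every known distribution on $n$ variables, conjunctions have an $\eta$-accurate correlational estimator of complexity $M(n,\eta)$ for labels of second moment at most $1$. Then $Q(k,\eps)\le\poly\big(k/\eps,\,M(\lceil Ck\log(k/\eps)\rceil,(\eps/k)^C)\big)$.
\end{enumerate}
\end{theorem}

General conjunctions reduce to monotone ones by doubling the number of variables.

The next consequence helps explain why the known bounds are so far apart. Proving an explicit $\omega(\log m)$ lower bound on the $\Sigma_2$ communication complexity of an $m$-bit function is a long-standing problem, which to our knowledge remains open~\cite{BFS86,GPW18}.

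\begin{corollary}\label{cor:cc}
If $Q(k,1/k)\le2^{k^{o(1)}}$, then inner product on $m$ bits has $\Sigma_2$ communication complexity $\omega(\log m)$. If $Q(k,1/k)\le k^{O(\log k)}$, then this complexity is $\Omega(\sqrt m)$, which is optimal.
\end{corollary}

Our reduction is efficient. This gives a conditional negative answer to the question of~\cite{NP24} about running time, since their tester makes only $2^{\widetilde O(\sqrt k)}$ queries at the gap below.

\begin{corollary}\label{cor:time}
Under the randomized Exponential Time Hypothesis, $\dist(f,\calJ_k)$ cannot be estimated to within $\pm k^{-11}$ in time $2^{o(k)}$, even for functions of $O(k)$ variables.
\end{corollary}

Finally, the polynomial quantum bound of~\cite{TY26} cannot extend to all parameters. We are not aware of an earlier superpolynomial quantum lower bound for this problem.

\begin{theorem}\label{thm:quantum}
There is a constant $\eps_0>0$ such that for $2^{-k/4}\le\eps\le\eps_0$, estimating $\dist(f,\calJ_k)$ to within $\pm\eps$ takes $(k/\log(1/\eps))^{\Omega(\log(1/\eps))}$ quantum queries.
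\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
 & Queries at gap $1/\poly(k)$ & Type\\\midrule
\cite{NP24} & $2^{\widetilde\Theta(\sqrt k)}$ & Non-adaptive\\
\cite{CPS26} & at most $2^{\widetilde O(k^{1/3})}$ & Adaptive\\
\cite{CP23} & at least $k^{\Omega(\log k)}$ & Adaptive\\
Theorem~\ref{thm:main} & between $W_1^{\Omega(1)}/\poly(k)$ and $\poly(k,W_2)$ & Adaptive\\
Theorem~\ref{thm:quantum} & at least $k^{\Omega(\log k)}$ & Quantum\\\bottomrule
\end{tabular}
\caption{Bounds for tolerant $k$-junta testing. Here $W_1$ and $W_2$ are taken at size $\widetilde\Theta(k)$ and error $1/\poly(k)$.}
\end{table}

\subsection{Technical Overview}

\paragraph{From Approximations to Testers.}
The best junta on $S$ is obtained by multiplying each Fourier coefficient $\widehat f(T)$ by $g_S(T)$ and taking the sign. The local estimators of~\cite{NP24} replace $g_S$ by a flat polynomial, so that one set of queries serves every $S$. We want to replace it by an approximation that is accurate only under the spectral distribution of $f$. There are two obstacles. Such an approximation may use functions $u_j(T)$ that cannot be implemented with queries. Moreover, the spectral distribution is unknown.

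For the first obstacle, a determinant argument shows that we may take the $u_j$ to be conjunctions, which can be implemented. For the second, we use Razborov's device from his proof of Bazzi's theorem~\cite{Baz09,Raz09} to obtain an approximator $a_S$ that is \emph{exact} when $T\subseteq S$. Its squared error is then at most $|T\setminus S|\,a_S(T)^2$, and the mean of this expression can be measured with queries. The tester keeps a guess for the spectral distribution and builds approximators for that guess. Either the measurements certify all of them at once, or they expose a flaw in the guess. In the latter case we apply multiplicative weights, as in query release~\cite{HR10,GHRU11}.

\paragraph{From Testers to Learners.}
We encode a labeled distribution as the covariance of a Gaussian field, and let $f$ be a noisy sign of that field. The distance from $f$ to $\calJ_k$ then reveals the correlation of the best conjunction. A tester sees only finitely many values of the field, and their joint law depends only on covariances. Each covariance is a statistical query.

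\paragraph{A Quantum Lower Bound.}
As in~\cite{CP23}, we hide $t\approx\log(1/\eps)$ irrelevant coordinates. We impose one parity constraint on each subcube that they span. This changes the distance to $\calJ_k$, but is invisible until the algorithm has touched a constant fraction of one subcube.

\subsection{Discussion}

Our results do not determine $Q(k,\eps)$, and they do not by themselves improve the known classical exponents. Three questions remain.
\begin{itemize}
\item Are $W_1$ and $W_2$ polynomially related? If so, Theorem~\ref{thm:main} is an exact characterization up to polynomial factors, and the two reductions of Theorem~\ref{thm:learning} form an equivalence.
\item Is $W_2(n,1/n)=n^{O(\log n)}$? If so, then $Q(k,1/k)=k^{\Theta(\log k)}$, and quantum queries give at most a polynomial saving in the worst case at this gap.
\item Both directions lose a polynomial factor in the gap. Is there a version of Theorem~\ref{thm:main} for constant gap?
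\end{itemize}

\section{Preliminaries}

\subsection{Fourier Analysis over $\bits^n$}

We follow~\cite{OD14}. For $F:\bits^m\to\mathbb R$ and a real function $a$ on subsets of $[m]$, the corresponding \emph{filter} is
\[
a[F]:=\sum_Ta(T)\widehat F(T)\chi_T .
\]
In particular $g_S[F]=\E[F\mid x_S]$. For Boolean $f$, the best junta on $S$ has correlation $\corr(f,S)=\|g_S[f]\|_1$ with $f$. Hence
\begin{equation}\label{eq:dist}
\dist(f,\calJ_k)=\tfrac12-\tfrac12\max_{|S|\le k}\corr(f,S).
\end{equation}
Multiplying $f$ by the parity of new variables shows that $Q(k,\eps)$ is non-decreasing in $k$.

A \emph{conjunction} is a function $\phi(T)=\one\{A\subseteq T,\ B\cap T=\emptyset\}$ with $A,B$ disjoint. Let $z$ be uniform on the coordinates in $A\cup B$ and equal to $1$ elsewhere. Then $\phi(T)=\E_z[\chi_A(z)\chi_T(z)]$, so
\begin{equation}\label{eq:access}
\phi[F](x)=\E_z[\chi_A(z)F(xz)],\qquad
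\sum_T\phi(T)\widehat F(T)^2=\E_{x,z}[\chi_A(z)F(x)F(xz)].
\end{equation}
Here $xz$ is the coordinatewise product. We have \emph{sample access} to $F:\bits^m\to[-1,1]$ if, given $x$, we can draw a fresh random sign with mean $F(x)$. With sample access, each quantity in~\eqref{eq:access} can be estimated to within $\pm\tau$, with failure probability $\beta$, from $O(\tau^{-2}\log(1/\beta))$ samples.

\subsection{Coordinate Oracles}

\begin{proposition}[{\cite{DMN19} and \cite[Corollary 4.7]{ITW21}}]\label{prop:oracles}
An algorithm making $\poly(k/\eps)$ queries to $f$ produces, with probability $0.99$, one procedure for each element of a set $I\subseteq[n]$ of size $m\le\poly(k/\eps)$, such that:
\begin{enumerate}
\item some $k$-junta on $I$ has distance at most $\dist(f,\calJ_k)+\eps$ from $f$;
\item on any input $x$, the procedure for $i\in I$ returns $x_i$ up to a fixed sign. It fails with probability at most $\beta$ and makes $\poly(k/\eps,\log(1/\beta))$ queries.
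\end{enumerate}
\end{proposition}

The fixed signs do not affect distances to juntas, and we ignore them. The procedures give sample access to $F(y):=\E[f(x)\mid x_I=y]$, as follows. Flip a random set of coordinates of density $1/(m+1)$ and see which procedures change value. After $\poly(m)$ trials, with high probability we have for each $i\in I$ a set $B_i\subseteq[n]$ with $B_i\cap I=\{i\}$. Now draw $x$ uniformly, and flip $B_i$ for each $i$ with $x_i\ne y_i$. The result is uniform on the subcube $x_I=y$, and we query $f$ there.

\subsection{Statistical Queries}\label{sec:sq}

Let $D$ be a distribution on pairs $(T,b)$ with $T\subseteq[n]$ and a label $b\in\{-1,0,1\}$. A \emph{statistical query}~\cite{Kea98} of tolerance $\tau$ is a function $\varphi(T,b)\in[-1,1]$, answered by any number within $\tau$ of $\E_D\varphi$. An algorithm has \emph{complexity} $M$ if it makes at most $M$ queries of tolerance at least $1/M$. Put
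\[
\opt(D):=\max_S\E_D[b\,g_S(T)].
\]
Identify an example with the set $T$ of its false variables. Then the $g_S$ are exactly the monotone conjunctions. For $\pm1$ labels, the error of $g_S$ is $\Pr[b=1]-\E[b\,g_S(T)]$. So proper agnostic learning means finding an $S$ that nearly attains $\opt(D)$.

A \emph{correlational estimator} knows a distribution $P$ on sets $T$. There is an unknown real label function $\ell(T)$, and the estimator may ask for $\E_P[\ell\varphi]$, up to the tolerance, for any $|\varphi|\le1$. It is \emph{$\eta$-accurate} if it estimates $\max_S\E_P[\ell g_S]$ to within $\pm\eta$ with probability $2/3$.

\section{Filters that Certify Their Own Error}

\subsection{Choosing a Dictionary Greedily}

We first show that if a family has a low-weight approximation, then a few of its own members approximately span it. The log-determinant potential is familiar from the analysis of greedy kernel methods~\cite{SKKS10}.

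\begin{lemma}\label{lem:greedy}
Let $\mathcal F$ be a finite family of functions in $L_2(P)$, where $P$ has finite support. Suppose that for every distribution $\nu$ on $\mathcal F$, the matrix $(T,g)\mapsto g(T)$ is within $\delta$ in $L_2(P\times\nu)$ of a matrix of weight at most $W$. Then there are $g_1,\dots,g_t\in\mathcal F$ with $t\le4W^2/\delta^2$ such that every $g\in\mathcal F$ has coefficients $c\in\mathbb R^t$ with
\[
\Big\|g-\sum_jc_jg_j\Big\|_{L_2(P)}\le3\delta
\qquad\text{and}\qquad\|c\|_2\le3 .
\]
\end{lemma}

\begin{proof}
Given the functions chosen so far, let
\[
r(g):=\min_c\Big(\Big\|g-\sum_jc_jg_j\Big\|^2+\delta^2\|c\|_2^2\Big).
\]
As long as some $g$ has $r(g)>8\delta^2$, add it to the list. When this stops, both conclusions hold. It remains to bound the length $t$ of the list.

Let $\Gamma$ be the Gram matrix of the list. By the Schur complement formula, adding $g$ multiplies $\det(I+\Gamma/\delta^2)$ by $1+r(g)/\delta^2$. So after $t$ steps this determinant is at least $9^t$.

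Write $\Gamma/\delta^2=M^{\top}M$, where $M(T,j)=\sqrt{P(T)}\,g_j(T)/\delta$. Apply the hypothesis with $\nu$ uniform on the list. This gives $M=A+E$, where $A$ has trace norm at most $W\sqrt t/\delta$ and $\|E\|_F^2\le t$.

Let $\sigma_j$ be the singular values of $M$. Let $Z$ have the same singular vectors as $M$, with singular values $\min(\sigma_j,1)$. We have $\ln(1+\sigma^2)\le\sigma^2$ for $\sigma\le1$, and $\ln(1+\sigma^2)\le2\sigma-1$ for $\sigma\ge1$. Therefore
\[
t\ln9\le\sum_j\ln(1+\sigma_j^2)\le2\langle Z,M\rangle-\|Z\|_F^2
\le2\|A\|_{\mathrm{tr}}+\|E\|_F^2\le\frac{2W\sqrt t}{\delta}+t .
\]
The third inequality uses $\|Z\|_{\mathrm{op}}\le1$ and $2\langle Z,E\rangle-\|Z\|_F^2\le\|E\|_F^2$. Since $\ln9>2$, we get $t\le4W^2/\delta^2$.
\end{proof}

\subsection{Making the Approximation Exact on Subsets of $S$}

Fix $m$, $k$ and $\gamma\in(0,1)$, and set
\[
\delta:=\frac{\sqrt\gamma}{6m^{3/2}},\qquad
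r:=\lceil\log_2(1/\delta^2)\rceil,\qquad
W:=W_2(2kr,\delta).
\]
Taking $P$ and $\nu$ to be point masses shows that $W\ge1/2$.

\begin{lemma}\label{lem:filters}
For every distribution $P$ on subsets of $[m]$ there is a list $\Phi$ of at most $L=O(mW^2/\delta^2)$ conjunctions with the following property. For each $S$ with $|S|\le k$, there is a linear combination $a_S$ of $\Phi$, with coefficients of $\ell_1$ norm at most $L$, such that
\[
a_S(T)=1\ \text{ whenever }T\subseteq S,
\qquad\text{and}\qquad
\E_{T\sim P}\big[\,|T\setminus S|\,a_S(T)^2\,\big]\le\gamma .
\]
\end{lemma}

\begin{proof}
Let $P'$ be the law of $T\cap[i-1]$, for $T\sim P$ and uniform $i\in[m]$. We apply Lemma~\ref{lem:greedy} to the family $\{g_S:|S|\le k\}$ in $L_2(P')$.

To check its hypothesis, fix $\nu$. Choose random functions $h_1,\dots,h_r:[m]\to[2k]$, and map a set $X$ to
\[
X^*:=\{(j,h_j(i)):j\in[r],\ i\in X\}.
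\]
If $T\subseteq S$ then $T^*\subseteq S^*$. Otherwise $T^*\subseteq S^*$ has probability at most $2^{-r}\le\delta^2$, because $|S|\le k$. So for some choice of the $h_j$, the matrix $g_{S^*}(T^*)$ is within $\delta$ of $g_S(T)$ in $L_2(P'\times\nu)$. By the definition of $W$, it is also within $\delta$ of a matrix of weight at most $W$. The hypothesis thus holds with error $2\delta$.

We obtain sets $S_1,\dots,S_t$ with $t\le W^2/\delta^2$. For each $S$ we obtain $\widetilde g_S=\sum_jc_jg_{S_j}$ with $\|c\|_1\le3\sqrt t$ and $\|g_S-\widetilde g_S\|_{L_2(P')}\le6\delta$.

Splitting according to the first element of $T\setminus S$ gives
\[
g_S(T)=1-\sum_{i\notin S}\one\{i\in T\}\,g_S(T\cap[i-1]).
\]
Following~\cite{Raz09}, define
\[
a_S(T):=1-\sum_{i\notin S}\one\{i\in T\}\,\widetilde g_S(T\cap[i-1]).
\]
Then $a_S(T)=1$ for $T\subseteq S$. Also, $a_S$ is a combination of the constant $1$ and the $mt$ conjunctions $\one\{i\in T\}\,g_{S_j}(T\cap[i-1])$, which do not depend on $S$. Its coefficients have $\ell_1$ norm at most $1+3m\sqrt t$.

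By Cauchy--Schwarz,
\[
\E_P[(a_S-g_S)^2]\le m^2\,\E_{P'}[(g_S-\widetilde g_S)^2]\le36m^2\delta^2 .
\]
Finally, $g_S$ vanishes whenever $T\setminus S\neq\emptyset$. Hence $|T\setminus S|\,a_S^2\le m\,(a_S-g_S)^2$ pointwise, and the mean of the left side is at most $36m^3\delta^2=\gamma$.
\end{proof}

The first property of $a_S$ gives the inequality
\begin{equation}\label{eq:cert}
(a_S(T)-g_S(T))^2\le|T\setminus S|\,a_S(T)^2\qquad\text{for every }T.
\end{equation}
This holds for every $T$, so it bounds the error of $a_S$ under \emph{any} distribution, and not only under $P$.

\section{Tolerantly Testing $f:\bits^n\to\bits$}

By Proposition~\ref{prop:oracles} and~\eqref{eq:dist}, it suffices to estimate $\max_{|S|\le k}\|g_S[F]\|_1$ given sample access to $F:\bits^m\to[-1,1]$, where $m\le\poly(k/\eps)$.

Let $\mu$ be the distribution with $\mu(T)=\widehat F(T)^2$ for $T\ne\emptyset$, and with its remaining mass on $\emptyset$. We write $\mu(\psi)$ and $P(\psi)$ for expectations.

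\begin{center}
\fbox{\parbox{0.93\textwidth}{
\textsc{Certify-and-Estimate}$(F,k,\eps)$:
\begin{enumerate}
\item Set $\gamma:=\eps^2/2$. Let $P$ be uniform on the subsets of $[m]$.
\item Compute $\Phi$ and $(a_S)$ for $P$ as in Lemma~\ref{lem:filters}, and set $\tau:=\gamma/(3mL^2)$.
\item For all $i\in[m]$ and $\phi,\phi'\in\Phi$, let $\psi:=\one\{i\in T\}\,\phi\,\phi'$. Compute an estimate $\widetilde\mu(\psi)$ of $\mu(\psi)$ to within $\pm\tau$.
\item If some $\psi$ has $|\widetilde\mu(\psi)-P(\psi)|>2\tau$, let $s$ be the sign of $\widetilde\mu(\psi)-P(\psi)$. Multiply $P(T)$ by $e^{s\tau\psi(T)}$, renormalize, and return to Step 2.
\item Draw $O(k\log(m+1)/\eps^2)$ uniform points $x$. At each of them, estimate $\phi[F](x)$ to within $\pm\eps/L$ for every $\phi\in\Phi$.
\item For each $S$, use these estimates to compute the empirical mean of $\min(1,|a_S[F](x)|)$. Output the largest such mean.
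\end{enumerate}}}
\end{center}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Each $\psi$ in Step 3 is a conjunction or is identically zero, and it vanishes at $\emptyset$. So the estimates in Steps 3 and 5 are available from~\eqref{eq:access}. At a logarithmic cost in queries, we may assume that all of them are accurate.

\emph{Termination.} When Step 4 updates $P$, we have $s(\mu(\psi)-P(\psi))>\tau$. By Hoeffding's lemma, $\mathrm{KL}(\mu\|P)$ decreases by
\[
s\tau\mu(\psi)-\ln\E_P[e^{s\tau\psi}]\ \ge\ s\tau(\mu(\psi)-P(\psi))-\tau^2/8\ \ge\ \tau^2/2 .
\]
The divergence starts at no more than $m$ and is never negative. So there are at most $2m/\tau^2$ updates.

\emph{Accuracy.} On reaching Step 5, every $\psi$ satisfies $|\mu(\psi)-P(\psi)|\le3\tau$. The function $|T\setminus S|\,a_S^2$ is a combination of the $\psi$'s with coefficients of $\ell_1$ norm at most $mL^2$. By Parseval's identity, \eqref{eq:cert} and Lemma~\ref{lem:filters}, every $S$ satisfies
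\[
\|a_S[F]-g_S[F]\|_2^2\le\mu\big(|T\setminus S|\,a_S^2\big)\le\gamma+3\tau mL^2=\eps^2 .
\]
Since $|g_S[F]|\le1$, the mean of $\min(1,|a_S[F]|)$ is within $\eps$ of $\|g_S[F]\|_1$. The estimates of Step 5 give $a_S[F](x)$ to within $\eps$. By Hoeffding's inequality and a union bound over the at most $(m+1)^k$ sets $S$, every empirical mean is within $\eps$ of its expectation, with probability $0.99$. So the output has error at most $3\eps$.

\emph{Queries.} The total is $\poly(k,m,L,1/\eps)$. We have $\delta=\poly(\eps/k)$ and $2kr=O(k\log(k/\eps))$. Rescaling $\eps$ gives the stated bound.
\end{proof}

\section{Lower Bound: From Testers to Learners}

The heart of this section is the following reduction. Throughout, $c$ denotes small positive constants and $n$ is sufficiently large.

\begin{proposition}\label{prop:reduction}
Let $2^{-n/5}\le\zeta\le1$ and $q:=Q(4n,c\zeta^2/n^6)$. For every $D$, the value $\opt(D)$ can be estimated to within $\pm\zeta$, with probability $0.6$, using $q^2+1$ statistical queries of tolerance $c\zeta/(nq^3)$.
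\end{proposition}

\subsection{Encoding a Labeled Distribution}

We build a distribution $\Lambda$ on subsets $V$ of $[n]\times\{0,1\}$ from two components.
\begin{itemize}
\item $\Lambda_{\mathrm{pair}}$: choose distinct $i,j\in[n]$ and bits $e,e'$ uniformly. Let $V=\{(i,e),(j,e')\}$.
\item $\Lambda_{\mathrm{main}}$: draw $(T,b)\sim D$ and a uniform $i\in\{0,\dots,n\}$. If $b=1$ and $i=0$, let $V=T\times\{1\}$. If $b=-1$ and $i\in T$, let $V=((T\cap[i-1])\times\{1\})\cup\{(i,0)\}$. Otherwise let $V=\emptyset$.
\end{itemize}
Put $\eta:=1/(16n^2)$. The distribution $\Lambda$ outputs $\emptyset$ with probability $3/4$. It draws from $\Lambda_{\mathrm{pair}}$ with probability $1/4-\eta$, and from $\Lambda_{\mathrm{main}}$ with probability $\eta$. Define
\[
J(U):=\Pr_{V\sim\Lambda}[V\subseteq U]
\qquad\text{and}\qquad
J^*:=\max_{|U|=n}J(U).
\]

\begin{lemma}\label{lem:encode}
Let $\kappa:=1-\frac1{n+1}\E_D\big[\one\{b=1\}+\one\{b=-1\}(|T|-1)\big]$. Then
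\[
J^*=\frac34+\frac14\Big(\frac14-\eta\Big)+\eta\Big(\kappa+\frac{\opt(D)}{n+1}\Big).
\]
\end{lemma}

\begin{proof}
Let $|U|=n$, and let $u_i\in\{0,1,2\}$ be the number of elements of $U$ in $\{i\}\times\{0,1\}$. Under $\Lambda_{\mathrm{pair}}$,
\[
\Pr[V\subseteq U]=\frac{n^2-\sum_iu_i^2}{4n(n-1)} .
\]
This equals $1/4$ if every $u_i$ is $1$, and is at most $1/4-1/(2n^2)$ otherwise. In the second case $J(U)$ loses at least $(1/4-\eta)/(2n^2)\ge\eta$, which $\Lambda_{\mathrm{main}}$ cannot outweigh. So the maximum is attained at a set of the form
\[
U_S:=(S\times\{1\})\cup(([n]\setminus S)\times\{0\}).
\]

Now consider $\Lambda_{\mathrm{main}}$, and count the values of $i$ for which $V\subseteq U_S$. If $b=0$, there are $n+1$. If $b=1$, there are $n+g_S(T)$. If $b=-1$, an index $i\in T$ counts exactly when it is the first element of $T\setminus S$, so there are $n+1-|T|+(1-g_S(T))$. Hence $\Pr[V\subseteq U_S]=\kappa+\E[b\,g_S(T)]/(n+1)$ under $\Lambda_{\mathrm{main}}$.
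\end{proof}

\subsection{The Random Function}

The function has $5n$ variables: an address $a\in\bits^{3n}$, and a string $x$ indexed by $[n]\times\{0,1\}$. Let $\sigma\in(0,1]$. Let all $\omega_{a,V}$ and $\xi_{a,x}$ be independent standard Gaussians, and set
\[
G(a,x):=\sum_V\sqrt{\Lambda(V)}\,\omega_{a,V}\,\chi_V(x),\qquad
Y(a,x):=\sigma G(a,x)+\xi_{a,x},\qquad
f:=\mathrm{sign}(Y).
\]

\begin{lemma}\label{lem:field}
With probability $0.99$,
\[
1-2\,\dist(f,\calJ_{4n})=\frac{2\sigma}{\pi}\sqrt{J^*}\pm O(\sigma^3+2^{-n/2}).
\]
\end{lemma}

\begin{proof}
Fix a set $Z$ of $4n$ variables. Say it omits $j\le n$ address variables, and let $U$ be its set of $x$-variables, so that $|U|=n+j$. Fixing the variables in $Z$ leaves a subcube of $2^n$ points.

Given $G$, the values of $f$ are independent, with means $\sqrt{2/\pi}\,\sigma G\pm O(\sigma^3|G|^3)$. The average of $G$ over a subcube is a centered Gaussian of variance $J(U)/2^j$. The average over a subcube of $f-\E[f\mid G]$ has variance at most $2^{-n}$. It follows that
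\[
\E[\corr(f,Z)]=\frac{2\sigma}{\pi}\sqrt{J(U)/2^j}\pm O(\sigma^3+2^{-n/2}).
\]

Next, $\corr(f,Z)$ is the average of $2^{3n-j}\ge2^{2n}$ independent $[0,1]$-valued random variables, one for each setting of the address variables in $Z$. By Hoeffding's inequality it is within $2^{-n/2}$ of its mean, except with probability $2\exp(-2^{n+1})$. Take a union bound over the at most $2^{5n}$ sets $Z$.

If $j\ge1$, then $J(U)/2^j\le1/2<J^*$. So the largest main term has $j=0$ and equals $(2\sigma/\pi)\sqrt{J^*}$. Now apply~\eqref{eq:dist}.
\end{proof}

\begin{lemma}\label{lem:simulate}
Any adaptive $q$-query algorithm on $f$ can be simulated, up to total variation distance $0.01$, with $q^2$ statistical queries of tolerance $\tau=c/(nq^3)$.
\end{lemma}

\begin{proof}
We simulate the real values of $Y$ at the queried points, which we may assume are distinct. Values at different addresses are independent. At a common address, the covariance of $Y(a,x)$ and $Y(a,x')$ is
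\[
\one\{x=x'\}+\sigma^2\,\E_{V\sim\Lambda}[\chi_V(xx')].
\]
The last expectation is the mean of a known $[-1,1]$-valued function of $(T,b)$. So one statistical query estimates it.

Suppose the values seen so far form the vector $y$. Let $\Sigma$ be the covariance matrix of $Y$ at those points, and let $v$ be the vector of their covariances with the next point. Each query point is determined by earlier values and the algorithm's coins. So the next value is conditionally Gaussian, with mean $v^\top\Sigma^{-1}y$ and variance $1+\sigma^2-v^\top\Sigma^{-1}v$. Because of the independent noise $\xi$, this variance is at least $1$ and $\Sigma\succeq I$. Also $\|v\|\le\sqrt q$.

The simulation uses the same formulas with estimates $\widetilde\Sigma$ and $\widetilde v$. We have
\[
\|\widetilde\Sigma-\Sigma\|_{\mathrm{op}}\le q\tau\le\tfrac12,\qquad
\|\widetilde\Sigma^{-1}-\Sigma^{-1}\|_{\mathrm{op}}\le2q\tau,\qquad
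\|\widetilde v-v\|\le\sqrt q\,\tau .
\]
So the mean changes by $O(q^{3/2}\tau\|y\|)$, and the variance by $O(q^2\tau)$.

With probability $0.999$, all $2^{5n}$ values of $Y$ are $O(\sqrt n)$ in absolute value, and then $\|y\|=O(\sqrt{qn})$. As long as this bound on $\|y\|$ holds, the true and simulated steps can be coupled to agree except with probability $O(q^2\sqrt n\,\tau)$. Summing over the $q$ steps proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
By Lemma~\ref{lem:encode}, it suffices to estimate $\kappa$ to within $\zeta/(4n)$ and $J^*$ to within $\Delta:=c\zeta/n^3$. The first takes one statistical query.

For the second, let $\sigma$ be a small constant multiple of $\Delta$. Simulate on $f$ a distance estimator whose error is a small constant multiple of $\sigma\Delta$. Since $\zeta\ge2^{-n/5}$, we have $2^{-n/2}=o(\sigma\Delta)$. Lemma~\ref{lem:field} then gives $\sqrt{J^*}$ to within $\Delta/3$, and so $J^*$ to within $\Delta$. By Lemmas~\ref{lem:field} and~\ref{lem:simulate}, this succeeds with probability at least $2/3-0.02$.
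\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main}(ii) and Theorem~\ref{thm:learning}}

\begin{proof}[Proof of Theorem~\ref{thm:learning}(a)]
Take $n=k$, and determine $S$ one coordinate at a time. Once $S\cap[j]=S_0$ is fixed, the best achievable value is $\opt(D')$. Here $D'$ is obtained from $D$ by replacing $(T,b)$ with
\[
\big(T\setminus[j],\ b\cdot\one\{T\cap[j]\subseteq S_0\}\big).
\]
A statistical query to $D'$ is a statistical query to $D$. Use Proposition~\ref{prop:reduction}, amplified by taking medians, to estimate the values of both extensions of $S_0$ to within $\eps/(2k)$. Keep the extension with the larger estimate. Each of the $k$ steps loses at most $\eps/k$.
\end{proof}

The remaining claims follow from a standard duality argument for statistical queries (cf.~\cite{Fel12}). Let $p'=\infty$ if $p=1$, and $p'=2$ if $p=2$.

\begin{lemma}\label{lem:dual}
Let $0<\delta<1$. Suppose that for every $P$ there is a $(\delta^2/20)$-accurate correlational estimator of complexity $M$ for labels with $\|\ell\|_{L_{p'}(P)}\le1$. Then $W_p(n,\delta)\le48M^2/\delta^2$.
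\end{lemma}

\begin{proof}
Suppose that $P,\nu$ witness $W_p(n,\delta)>W$. The matrices within $\delta$ in $L_p(P\times\nu)$ of a matrix of weight at most $W$ form a closed convex set, and $g_S(T)$ lies outside it. Separation gives $\psi(T,S)$ with $\|\psi\|_{p'}=1$ and
\[
\E[\psi(T,S)\,g_S(T)]>\delta+W\max_{|u|,|v|\le1}\E[\psi(T,S)u(T)v(S)].
\]
The left side is at most $1$. So it exceeds $\delta$, and the maximum is at most $1/W$.

Let $\alpha(S):=\E_T[\psi\,g_S]$ and $\rho(S):=\|\psi(\cdot,S)\|_{p'}$. Then $\alpha\le\rho$ and $\E[\rho^2]\le1$. Call $S$ \emph{good} if $\alpha(S)\ge\delta/2$ and $\rho(S)\le4/\delta$. Sets with $\alpha<\delta/2$ contribute at most $\delta/2$ to $\E[\alpha]$, and sets with $\rho>4/\delta$ contribute at most $\delta/4$. Hence $S$ is good with probability at least $\delta^2/16$. For good $S$, the label function $\ell_S:=(\delta/4)\psi(\cdot,S)$ has norm at most $1$ and optimum at least $\delta^2/8$.

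Run the estimator and answer every query with $0$. These answers are valid for $\ell=0$, so with probability $2/3$ the output is at most $\delta^2/20$. For each fixed query $\varphi$ we have $\E_S|\E_T[\ell_S\varphi]|\le1/W$. By Markov's inequality and a union bound, all the answers are also valid for a random good $S$, except with probability $16M^2/(\delta^2W)$. On $\ell_S$ the output must exceed $\delta^2/20$ with probability $2/3$. Therefore $16M^2/(\delta^2W)\ge1/3$.
\end{proof}

For $p=2$, Lemma~\ref{lem:dual} and Theorem~\ref{thm:main}(i) prove Theorem~\ref{thm:learning}(b).

For $p=1$, regard $\ell(T)\in[-1,1]$ as the conditional mean of a $\pm1$ label $b$. Every statistical query has the form $\varphi_0(T)+b\,\varphi_1(T)$ with $|\varphi_1|\le1$. When $P$ is known, it can be answered with one correlational query. So Proposition~\ref{prop:reduction}, amplified, supplies the estimator required by Lemma~\ref{lem:dual}. This proves Theorem~\ref{thm:main}(ii).

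\subsection{Communication and Running Time}

A two-party function has $\Sigma_2$ cost $s$ if its set of $1$-inputs is a union of $2^s$ sets, each an intersection of $2^s$ complements of rectangles~\cite{BFS86}.

\begin{proof}[Proof of Corollary~\ref{cor:cc}]
Suppose that inner product $\mathrm{IP}$ on $m$ bits has cost $s$, where we may assume that $s$ is large. One of the $2^s$ sets has density at least $2^{-s-2}$, and $\mathrm{IP}=1$ on all of it. If its rectangles are $X_i\times Y_i$, then its indicator is $g_{S(y)}(T(x))$, where
\[
T(x)=\{i:x\in X_i\}\qquad\text{and}\qquad S(y)=\{i:y\notin Y_i\}.
\]
For uniform $x$ and $y$, the sets $T(x)$ and $S(y)$ are independent.

This indicator has correlation at least $2^{-s-2}$ in absolute value with $(-1)^{\mathrm{IP}}$. By Lindsey's lemma, a matrix of weight $W$ has correlation at most $W2^{-m/2}$ with $(-1)^{\mathrm{IP}}$. Hence $W_1(2^s,2^{-s-3})\ge2^{m/2-s-3}$. By Theorem~\ref{thm:main}(ii) and the monotonicity of $Q$,
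\[
m\le O\big(s+\log Q(K,1/K)\big)\qquad\text{for some }K=2^{\Theta(s)} .
\]
The first hypothesis gives $m\le2^{o(s)}$, and the second gives $m=O(s^2)$. The matching upper bound $O(\sqrt m)$ comes from guessing the inner products of $\sqrt m$ blocks and checking each block.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:time}]
Take a graph with $n$ vertices and $e$ edges. Let $D$ be uniform over the vertices, labeled $1$, and the edges, labeled $-1$. Then $(n+e)\opt(D)$ is the maximum over $S$ of $|S|$ minus the number of edges inside $S$. This maximum is the independence number.

Apply Proposition~\ref{prop:reduction} with $\zeta=1/(3n^2)$. It needs $k=4n$ and gap $\Omega(n^{-10})$. Statistical queries to $D$ can be answered exactly in polynomial time, and the Gaussian sampling needs only inverse-polynomial precision in $n$ and $q$. So a tester running in time $2^{o(k)}$ computes the independence number in randomized time $2^{o(n)}$. This contradicts the hypothesis~\cite{IPZ01}.
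\end{proof}

\section{Quantum Lower Bound}

Let $t:=\lfloor\frac23\log_2(1/(8\eps))\rfloor$, $N:=2^t$ and $n:=k+t$. Then $t\le k/6$ and $\eps\le N^{-3/2}/8$. By the choice of $\eps_0$, we may assume that $t$ is large.

\subsection{The $\mathcal D_{\mathrm{yes}}$ and $\mathcal D_{\mathrm{no}}$ Distributions}

For a $t$-set $R\subseteq[n]$, an \emph{$R$-fiber} is a subcube obtained by fixing the variables outside $R$. Let $\mathcal D_R$ be uniform over the functions whose values multiply to $-1$ on every $R$-fiber. Let $\mathcal D_{\mathrm{yes}}$ be $\mathcal D_R$ for a uniformly random $R$. Let $\mathcal D_{\mathrm{no}}$ be uniform over all functions.

\begin{proposition}
An estimator with error $\eps$ distinguishes $\mathcal D_{\mathrm{yes}}$ from $\mathcal D_{\mathrm{no}}$ with constant advantage.
\end{proposition}

\begin{proof}
Let $H(y):=|y_1+\dots+y_N|$ on $\bits^N$. Its discrete derivative in the last variable is the majority of the other $N-1$ variables. So its top Fourier coefficient is that of majority~\cite[Theorem 5.19]{OD14}:
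\[
\widehat H([N])=-\binom{N-2}{N/2-1}2^{-(N-2)}\le-\frac1{\sqrt{2N}} .
\]
Conditioning on $\prod_iy_i=-1$ therefore raises $\E[H]$ by at least $1/\sqrt{2N}$.

For a $k$-set $S$, the quantity $\corr(f,S)$ is the average of $H/N$ over $2^k$ fibers. These fibers are independent under $\mathcal D_{\mathrm{no}}$, and also under $\mathcal D_R$ when $S=[n]\setminus R$. By Hoeffding's inequality and a union bound, with probability $0.99$ each of these averages is within $N^{-3/2}/20$ of its mean. By~\eqref{eq:dist}, the distances under the two distributions then differ by at least $0.3N^{-3/2}>2\eps$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quantum}}

We use a hybrid argument~\cite{BBBV97} in the Fourier basis of the oracle~\cite{Zha19}. Consider a $q$-query algorithm with controlled phase queries. Its state after $j$ queries has the form
\[
\psi_j(f)=\sum_{U\subseteq\bits^n,\ |U|\le j}\Big(\prod_{x\in U}f(x)\Big)v_{j,U},
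\qquad\text{with}\qquad\sum_U\|v_{j,U}\|^2=1 .
\]
Write $\|\cdot\|_R$ and $\|\cdot\|_{\mathrm{no}}$ for the $L_2$ norms of vector-valued functions of $f$ under $\mathcal D_R$ and $\mathcal D_{\mathrm{no}}$.

Under $\mathcal D_R$, the fibers are independent, and $f$ is uniform on any proper subset of a fiber. So the monomials indexed by sets $U$ with fewer than $N/2$ points in every $R$-fiber are orthonormal. The two norms agree on functions built from such monomials.

Call $U$ \emph{light} if it has at most $N/4$ points in every $R$-fiber. Let $\phi_j$ be the part of $\psi_j$ on light sets, and let $h_j:=\|\psi_j-\phi_j\|_{\mathrm{no}}$.

Let $O_j$ be the $j$th step of the algorithm. It is unitary for each $f$, and it changes each $U$ by at most one point. So $O_j\phi_{j-1}-\phi_j$ involves only sets with at most $N/4+1<N/2$ points in each fiber. Since $O_j\psi_{j-1}=\psi_j$,
\[
\|O_j\phi_{j-1}-\phi_j\|_R=\|O_j\phi_{j-1}-\phi_j\|_{\mathrm{no}}\le h_{j-1}+h_j .
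\]
As $\phi_0=\psi_0$, summing over $j$ gives $\|\psi_q-\phi_q\|_R\le2\sum_jh_j$.

The projection of $\phi_q$ onto the accepting subspace has the same norm under both distributions. So the square roots of the two acceptance probabilities differ by at most $3\sum_jh_j$, and the probabilities themselves by at most $6\sum_jh_j$.

It remains to average over $R$. For $t\ge11$, a Hamming ball of radius $t/4$ in $\bits^t$ has at most $N/4$ points. So a set $U$ that is not light contains two points that differ in at least $t/4$ coordinates, all of them in $R$. For a fixed pair of points this has probability at most $(t/n)^{t/4}$. Hence
\[
\E_R[h_j^2]\le q^2(t/n)^{t/4},
\]
and the distinguishing advantage is at most $6q^2(t/n)^{t/8}$. Constant advantage requires $q=\Omega((n/t)^{t/16})$, which proves the theorem. \qed

\end{document}
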